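\documentclass{amsart}
\usepackage{a4wide}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{corollary}{Corollary}
\newtheorem{definition}{Definition}
\newtheorem{conjecture}{Conjecture}
\newtheorem{quoted}{Lemma}
\renewcommand{\thequoted}{\Alph{quoted}}
\theoremstyle{remark}
\newtheorem{remark}{Remark}

\newcommand{\N}{\mathbb{N}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\A}{\mathbb{A}}
\newcommand{\Pp}{\mathbb{P}}
\newcommand{\eps}{\varepsilon}

\title{Sums of $k$ unit fractions and a divisor bound in higher dimensions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We show that for every fixed $k$ a rational number $\frac mn$ has $O_{k,\eps}(n^{\eps})$ representations as a sum of $k$ unit fractions, and that this remains true after summing over all numerators $m$. Such a bound was suggested by Heath-Brown for $k=3$ and was open for every $k\geq 3$. The proof rests on Vojta's height inequality, of which OpenAI has recently released a proof. We apply it to fibre powers in order to cover the solutions by few hypersurfaces, and we use the minimal model program to show that this step can be repeated on every subvariety on which no subsum vanishes. As a consequence, the number of representations of $1$ as a sum of $k$ unit fractions is $\exp(o(2^k))$.
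\end{abstract}

\maketitle

\section{Introduction}

Given positive integers $m$, $n$ and $k$, we ask how many solutions in positive integers the equation
\begin{equation}\label{eq:main}
\frac mn=\sum_{i=1}^k\frac1{a_i}
\end{equation}
can have. The survey of Bloom and Elsholtz \cite{BlE} gives an account of this and of related questions. Following Browning and Elsholtz \cite{BE}, we write $f_k(m,n)$ for the number of solutions with $a_1\leq\dots\leq a_k$.

For $k=2$ the equation factors as $(ma_1-n)(ma_2-n)=n^2$, and the divisor bound gives $f_2(m,n)\ll_\eps n^\eps$. For larger $k$ the known bounds lose a power of $n$. The best studied case is the equation of the Erd\H{o}s--Straus conjecture, where Elsholtz and Tao \cite{ET} obtained $f_3(4,p)\ll_\eps p^{3/5+\eps}$ for primes $p$. For arbitrary $m$ and $n$ one has
\begin{align*}
f_3(m,n)&\ll_\eps n^\eps\Big(\frac nm\Big)^{2/3} &&\text{(Browning and Elsholtz \cite{BE})},\\
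f_3(m,n)&\ll_\eps n^\eps\Big(\frac{n^3}{m^2}\Big)^{1/5} &&\text{(Elsholtz and Planitzer \cite{EP1})}.
\end{align*}
Concerning longer sums, Elsholtz and Planitzer \cite{EP2} proved
\[
f_4(m,n)\ll_\eps n^\eps\min\Big\{\frac{n^{3/2}}{m^{3/4}},\frac{n^{8/5}}{m}\Big\}
\]
and, for $k\geq5$,
\begin{equation}\label{eq:EPk}
f_k(m,n)\ll_\eps (kn)^\eps\Big(\frac{k^{4/3}n^2}{m}\Big)^{(8/5)\cdot2^{k-5}}.
\end{equation}

The truth is expected to be much smaller. The following statement was suggested for $k=3$ by Heath-Brown, as reported in \cite{EP2}, and for all $k$ by Huang and Vaughan \cite[Section 5]{HV}.

\begin{conjecture}\label{conj}
For fixed $k$ and $m$ and every $\eps>0$ we have $f_k(m,n)\ll n^\eps$.
\end{conjecture}

Elsholtz and Planitzer \cite[Conjecture 1]{EP2} predict more precisely that $n^\eps$ may be replaced by $\exp(C_{m,k}\log n/\log\log n)$.

The bounds above come from parametrizing the solutions and fixing enough parameters for the divisor bound to control the others. In this paper we prove Conjecture \ref{conj} by a different route. Its main input is Vojta's height inequality, conjectured in \cite{Vo87,Vo98}. This inequality is Theorem A of a preprint of OpenAI \cite{OAI}, dated 11 December 2026 and accompanied by a Lean formalization. We state the case we need as Lemma \ref{lem:vojta} and do not reprove it. \emph{All theorems of this paper depend on it.} The other results we use are published.

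The proof has two parts.
\begin{itemize}
\item We show that on an affine variety with pseudo-effective log canonical class, the integral points of size at most $N$ lie on $O(N^\eps)$ proper subvarieties of bounded degree. This is uniform in the coefficients of the variety.
\item We have no control over which subvarieties arise. We therefore show that \emph{every} subvariety through a solution of \eqref{eq:main} has pseudo-effective log canonical class, so that the first part can be repeated until only points remain.
\end{itemize}

Several ideas in the first part are borrowed. McKinnon \cite{McK} deduced from Vojta's conjecture that rational points on a fixed variety of non-negative Kodaira dimension repel each other, and used this to count them. Silverman \cite{Si} observed that the conjecture, applied to a blow-up, bounds common divisors. The use of fibre powers to gain uniformity goes back to Caporaso, Harris and Mazur \cite{CHM}. The division of the points into residue classes, with one auxiliary hypersurface for each class, follows Heath-Brown's determinant method \cite{HB}. Radomskii \cite{Ra} has recently applied the new height inequality to many divisors at once, and shown that an interval $[x,x+xn^{-\eps}]$ contains $O_\eps(1)$ divisors of $n$.

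We obtain Conjecture \ref{conj} in a form which allows a summation over the numerator.

\begin{theorem}\label{thm:main}
For $k,n\in\N$ and $\eps>0$ we have
\[
\sum_{m\geq1}f_k(m,n)\ll_{k,\eps}n^\eps .
\]
In particular $f_k(m,n)\ll_{k,\eps}n^\eps$, uniformly in $m$.
\end{theorem}

Let $A_k(n)$ be the number of $m\in\N$ for which \eqref{eq:main} is soluble. Croot, Dobbs, Friedlander, Hetzel and Pappalardi \cite{CDFHP} showed that $A_2(n)\ll_\eps n^\eps$. For $k\geq3$, Lebowitz-Lockard and Souza \cite{LS} bounded the number of such $m\leq n$ by $n^{1-2^{2-k}+o(1)}$. Theorem \ref{thm:main} gives at once:

\begin{corollary}\label{cor:A}
For every $k\in\N$ and $\eps>0$ we have $A_k(n)\ll_{k,\eps}n^\eps$.
\end{corollary}

The positivity of the denominators is used only to prevent subsums from vanishing. Theorem \ref{thm:main} is a special case of the next result, which for $k=1$ is the classical divisor bound.

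\begin{theorem}\label{thm:signed}
Let $c_1,\dots,c_k$ be non-zero integers of absolute value at most $N$, and let $\eps>0$. The number of $k$-tuples $(a_1,\dots,a_k)$ of non-zero integers with
\[
\sum_{i=1}^k\frac{c_i}{a_i}\in\Z\qquad\text{and}\qquad\sum_{i\in I}\frac{c_i}{a_i}\neq0\quad\text{for all non-empty }I\subset\{1,\dots,k\}
\]
is $O_{k,\eps}(N^\eps)$.
\end{theorem}

\begin{remark}
The condition on subsums cannot be dropped, as $\frac1a+\frac1{-a}=0$ shows. Also, since $2f_2(1,n)-1$ is the number of divisors of $n^2$, the bound $n^\eps$ cannot be replaced by a power of $\log n$. We do not determine how the implied constants depend on $k$ and $\eps$, and the more precise prediction of Elsholtz and Planitzer remains open.
\end{remark}

When $k$ grows, Theorem \ref{thm:main} allows us to replace the constant $\frac85$ in the exponent of \eqref{eq:EPk} by an arbitrarily small one.

\begin{theorem}\label{thm:many}
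For every $\eps>0$ there is a $k(\eps)$ such that for all $k\geq k(\eps)$ and all $n\in\N$
\[
\sum_{m\geq1}f_k(m,n)\leq(2n)^{\eps2^k}.
\]
\end{theorem}

This has consequences for the representations of $1$. The previous bound was $f_k(1,1)<c_0^{(1/5+\eps)2^k}$ for large $k$, where $c_0=1.5979\ldots$, see \cite{EP2}. In the other direction, Konyagin's lower bound \cite{Ko} was recently improved to $\log\log f_k(1,1)\gg k$ by OpenAI \cite{OAI2}; see also Bloom and van Doorn \cite{BvD}.

We also consider two quantities going back to Erd\H{o}s and Graham and studied in \cite{OAI2,BvD}. Let $v(k)$ be the least integer greater than $1$ which is not a denominator in any representation of $1$ by $k$ distinct unit fractions. Let $\ell(n)$ be the least $k$ such that every $\frac mn$ with $1\leq m<n$ is a sum of at most $k$ unit fractions. The argument of Erd\H{o}s \cite{Er} gives $\ell(n)\geq\log_2\log n-O(1)$, and $\ell(n)\ll\log\log n$ by \cite{OAI2}.

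\begin{corollary}\label{cor:one}
\begin{enumerate}
\item As $k\to\infty$ we have $\log f_k(1,1)=o(2^k)$.
\item The equation
\[
1=\sum_{i=1}^k\frac1{a_i}+\frac1{a_1\cdots a_k}
\]
has at most $\exp(o(2^k))$ solutions in positive integers.
\item As $k\to\infty$ we have $\log v(k)=o(2^k)$.
\item As $n\to\infty$ we have $\ell(n)-\log_2\log n\to\infty$.
\end{enumerate}
\end{corollary}

\begin{remark}
Let $u_0=1$ and $u_{j+1}=u_j(u_j+1)$, so that $\log u_j\sim2^j\log c_0$. From $1=\sum_{i<j}\frac1{u_i+1}+\frac1{u_j}$ we get $f_{j+3}(1,1)\geq f_3(1,u_j)$. Hence any proof of part (1) must establish the case $k=3$, $m=1$ of Conjecture \ref{conj} along this sequence.
\end{remark}

We close the introduction with some notation. Varieties are irreducible and complex, subvarieties are closed, and a variety over $\Q$ is assumed to remain irreducible over $\C$. We abbreviate ``reduced with simple normal crossings'' to snc, and allow an snc divisor to be zero. Preimages written with the exponent $-1$ carry the reduced structure, and $K_X$ is a canonical divisor of $X$. The maximum norm of a vector $x$ is $|x|$, and for $Y\subset\A^s$ we put
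\[
Y(N)=\{x\in Y\cap\Z^s:|x|\leq N\}.
\]
The letter $p$ denotes a prime, $\log$ is the natural logarithm and $\log_2$ the logarithm to base $2$. Subscripts to $\ll$ and $O$ list the parameters on which the constants may depend.

\section{Models and heights}\label{sec:models}

In this section we divide affine varieties into two classes, according to the sign of a divisor class. We then quote the results which relate this class to heights and to fibrations.

Let $X$ be a smooth projective variety with an ample divisor $A$. A $\Q$-divisor $M$ is \emph{pseudo-effective} if, for every rational $\eta>0$, some positive multiple of $M+\eta A$ is linearly equivalent to an effective divisor. This property is preserved under sums, under pull-back by surjective morphisms and under push-forward by birational morphisms. If an algebraic family of curves sweeps out a dense subset of $X$, then a pseudo-effective divisor has non-negative degree on its members. On a point we regard the zero divisor as pseudo-effective.

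Let $\mu\colon X'\to X$ be a birational morphism of smooth projective varieties, and suppose that $D$ and $D'=\mu^{-1}(D)$ are snc divisors. Differential forms with logarithmic poles along $D$ pull back to forms with logarithmic poles along $D'$. Hence
\begin{equation}\label{eq:ram}
K_{X'}+D'=\mu^*(K_X+D)+R,
\end{equation}
where $R$ is effective and $\mu_*R=0$.

\begin{definition}
A \emph{model} of a subvariety $Y\subset\A^s$ is a smooth projective variety $X$ with an snc divisor $D$ and a proper birational morphism $X\setminus D\to Y$. We call $Y$ \emph{non-negative} if the log canonical divisor $K_X+D$ is pseudo-effective, and \emph{negative} otherwise.
\end{definition}

Models exist by resolution of singularities. A line is negative, since $K_X+D$ has degree $-1$. The hyperbola $xy=n$ is non-negative, since here the degree is $0$.

\begin{lemma}\label{lem:model}
Whether $Y$ is non-negative does not depend on the model. If $Y$ is non-negative, then so is $Y^r$ for every $r\in\N$.
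\end{lemma}

\begin{proof}
Given two models, choose a smooth projective $X'$ with compatible birational morphisms to both of them and to the closure of $Y$ in $\Pp^s$, such that the preimage $D'$ of the hyperplane at infinity is snc. By properness, $D'$ is also the preimage of the divisor $D$ of either model. By \eqref{eq:ram}, $K_X+D$ is pseudo-effective if and only if $K_{X'}+D'$ is.

The $r$-fold product of a model of $Y$ is a model of $Y^r$. Its log canonical divisor is the sum of the pull-backs of $K_X+D$ from the factors.
\end{proof}

Now let $X$ be a smooth projective variety over $\Q$. We use the logarithmic Weil heights $h_M$ on $X(\Q)$, see \cite[Chapter 2]{BG}. For an effective divisor $D$ and $P\notin D$, the height $h_D(P)$ is, up to $O(1)$, the sum of the local heights $\lambda_{D,\infty}(P)$ and $\lambda_{D,p}(P)$. Each local height is bounded below by a constant, and almost all of these constants are zero. For almost all $p$, the number $\lambda_{D,p}(P)/\log p$ is the intersection multiplicity of $P$ and $D$ at $p$, after spreading out $X$ and $D$ over some ring $\Z[1/q]$.

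The height of an effective divisor is bounded below outside its support. This gives two standard facts, each valid outside a proper closed subset of $X$.
\begin{itemize}
\item[(H1)] If $M$ is pseudo-effective, $A$ is ample and $\eta>0$, then $h_M\geq-\eta h_A-O(1)$.
\item[(H2)] If $H$ is big and $M$ is any divisor, then $h_M\leq Ch_H+O(1)$ for some $C\in\N$.
\end{itemize}
We apply (H2) when $H$ is the pull-back of an ample divisor under a morphism which is birational onto its image.

The following is the case of $\Q$-rational points in \cite[Theorem A]{OAI}. That theorem is stronger, since it treats points of bounded degree and has a truncated counting function, as in \cite[Conjecture 2.3]{Vo98}.

\begin{quoted}[Vojta's height inequality]\label{lem:vojta}
Let $X$ be a smooth projective variety over $\Q$, let $D$ be an snc divisor and $A$ an ample divisor on $X$, both defined over $\Q$, and let $\eta>0$. There is a proper closed subset $Z\subset X$ containing $D$ such that for all $P\in X(\Q)\setminus Z$
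\[
h_{K_X+D}(P)\leq\sum_p\lambda_{D,p}(P)+\eta h_A(P)+O(1).
\]
\end{quoted}

The next result follows from the first inequality of Theorem 2.1 in the corrigendum to Fujino's paper \cite{Fu}, because a divisor is pseudo-effective precisely when its numerical dimension $\kappa_\sigma$ is non-negative. ``Very general'' means outside a countable union of proper closed subsets.

\begin{quoted}\label{lem:fujino}
Let $\pi\colon X\to W$ be a surjective morphism of smooth projective varieties with connected fibres. Let $D$ and $D_W$ be snc divisors on $X$ and $W$ with $\pi^{-1}(D_W)\subset D$. Suppose that $K_F+D|_F$ is pseudo-effective for a very general fibre $F$, and that $K_W+D_W$ is linearly equivalent to an effective divisor. Then $K_X+D$ is pseudo-effective.
\end{quoted}

\section{Subvarieties for sums of $k$ unit fractions}\label{sec:sub}

This section contains the step which uses the shape of equation \eqref{eq:main}. The idea is visible on a curve. A negative curve has only one place at infinity. If $\sum\frac1{a_i}$ is constant on such a curve, then all non-constant terms $\frac1{a_i}$ vanish at this place, and so their sum is zero. To extend this to higher dimensions we use the theorem of Birkar, Cascini, Hacon and McKernan \cite[Corollary 1.3.3]{BCHM}. The last sentence below comes from the contraction theorem \cite[Theorem 3.7]{KM}.

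\begin{quoted}\label{lem:bchm}
Let $X$ be a smooth projective variety, and let $\Delta$ be a $\Q$-divisor with snc support and coefficients in $[0,1)$. Suppose that $K_X+\Delta$ is not pseudo-effective. Then there are
\begin{itemize}
\item a birational map $\phi\colon X\dashrightarrow X'$ to a normal $\Q$-factorial projective variety, such that $\phi^{-1}$ contracts no divisor, and
\item a surjective morphism $\pi\colon X'\to W$ with connected fibres to a normal projective variety of smaller dimension,
\end{itemize}
such that $-(K_{X'}+\phi_*\Delta)$ is ample on the fibres of $\pi$. If $W$ is a point, then $\operatorname{Pic}(X')\otimes\Q$ is one-dimensional.
\end{quoted}

\begin{lemma}\label{lem:geom}
Let $X$ be a smooth projective variety with an snc divisor $D$. Let $a_1,\dots,a_k$ be non-zero regular functions on $X\setminus D$ with the following properties.
\begin{enumerate}
\item[(i)] The map $(a_1,\dots,a_k)$ has finite fibres on a dense open subset of $X\setminus D$.
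\item[(ii)] The function $w=\sum_{i=1}^k\frac1{a_i}$ is regular on $X\setminus D$.
\item[(iii)] For every non-empty $I\subset\{1,\dots,k\}$ the rational function $\sum_{i\in I}\frac1{a_i}$ is non-zero.
\end{enumerate}
Then $K_X+D$ is pseudo-effective.
\end{lemma}

\begin{proof}
We use induction on $\dim X$, the case of a point being trivial. Suppose that $\dim X\geq1$ and that $K_X+D$ is not pseudo-effective.

There is an effective ample $\Q$-divisor $A$ for which $K_X+D+A$ is still not pseudo-effective. For small rational $\eta>0$ the divisor $A+\eta D$ is ample. By Bertini's theorem it is $\Q$-linearly equivalent to $\frac1lA'$, where $l\geq2$ and $D+A'$ is snc. We apply Lemma \ref{lem:bchm} to
\[
\Delta=(1-\eta)D+\tfrac1lA'\sim_\Q D+A
\]
and put $D'=\phi_*D$. Every prime divisor of $X'$ comes from a prime divisor of $X$. Hence $a_1,\dots,a_k$ and $w$ have no poles outside $D'$, and by normality they are regular on $X'\setminus D'$.

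By a \emph{resolution} we mean a birational morphism $\mu\colon\tilde X\to X'$ from a smooth projective variety, such that the union $\tilde D$ of $\mu^{-1}(D')$ and the exceptional locus is an snc divisor. Every resolution $(\tilde X,\tilde D)$ satisfies (i)--(iii). We make two observations about it.

\smallskip
(a) \emph{If $F$ is a general fibre of $\pi\circ\mu$, then $K_F+\tilde D|_F$ is not pseudo-effective.}

The map $\mu$ is an isomorphism outside a closed set $Z\subset X'$ of codimension at least $2$. Let $\Gamma$ be a curve cut out on a general fibre of $\pi$ by general hyperplane sections. Then $\Gamma$ misses $Z$ and is not contained in the support of $\phi_*A$. It lifts isomorphically to a curve in $F$, and
\[
(K_F+\tilde D|_F)\cdot\Gamma=(K_{X'}+D')\cdot\Gamma\leq(K_{X'}+\phi_*\Delta)\cdot\Gamma<0 .
\]
These curves sweep out a dense subset of $F$, which proves (a).

\smallskip
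(b) \emph{If $F$ is a general fibre of a morphism with connected fibres from $\tilde X$ onto a variety of positive dimension, then $K_F+\tilde D|_F$ is pseudo-effective.}

Indeed, $F$ is a smooth variety and $\tilde D|_F$ is snc. Moreover $F$ meets the dense open set on which the map in (i) has finite fibres and on which none of the $a_i$ and none of the sums in (iii) vanishes. Thus (i)--(iii) hold on $F$, and the induction hypothesis applies.

\smallskip
Together, (a) and (b) show that $W$ is a point. So $\operatorname{Pic}(X')\otimes\Q$ is one-dimensional, and (a) says that $K_{\tilde X}+\tilde D$ is not pseudo-effective for any resolution. We now distinguish two cases.

\begin{enumerate}
\item Suppose that $D'$ has at most one component. Let $I$ be the set of $i$ for which $a_i$ is not constant. It is non-empty by (i). A non-constant rational function on $X'$ has a pole along some prime divisor. Hence $D'$ is a prime divisor, and every $a_i$ with $i\in I$ has a pole along it. The function $u=\sum_{i\in I}\frac1{a_i}$ therefore vanishes along $D'$. It differs from $w$ by a constant, so it has no pole outside $D'$ either. Thus $u$ is constant, and this constant is zero. This contradicts (iii).

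\item Suppose that $D'$ has two distinct components $E_1$ and $E_2$. Their classes in $\operatorname{Pic}(X')\otimes\Q$ are positive multiples of each other. So there is a rational function $g$ with divisor $q_1E_1-q_2E_2$, where $q_1,q_2\in\N$. Choose a resolution on which $g$ is a morphism to $\Pp^1$, and let $\tilde X\to C\to\Pp^1$ be its Stein factorization. Let $D_C$ be the preimage of $\{0,\infty\}$ on the smooth curve $C$.

Since $g$ is a unit on $X'\setminus D'$, the preimage of $D_C$ is contained in $\tilde D$. The form $dg/g$ is a non-zero section of $K_C+D_C$. By (b) and Lemma \ref{lem:fujino}, the divisor $K_{\tilde X}+\tilde D$ is pseudo-effective, which is again a contradiction.\qedhere
\end{enumerate}
\end{proof}

\section{Upper bounds on integral points}\label{sec:points}

The aim of this section is the following general estimate. Its implied constant does not depend on the coefficients of the variety.

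\begin{theorem}\label{thm:points}
Let $V\subset\A^s$ be a subvariety of degree at most $e$, and let $N\geq2$ and $\eps>0$. The number of points of $V(N)$ which lie on no negative subvariety of $V$ is $O_{s,e,\eps}(N^\eps)$.
\end{theorem}

We first work in an algebraic family. To pass from its special members to the generic one we use the theorem of Boucksom, Demailly, P\u{a}un and Peternell \cite[Theorem 2.2]{BDPP}.

\begin{quoted}\label{lem:bdpp}
A divisor $M$ on a smooth projective variety $X$ of dimension $d\geq1$ fails to be pseudo-effective if and only if there are a birational morphism $\mu\colon X^*\to X$ from a smooth projective variety and very ample divisors $H_1,\dots,H_{d-1}$ on $X^*$ with $\mu^*M\cdot H_1\cdots H_{d-1}<0$.
\end{quoted}

Fix $s,e,d\in\N$, and put $\nu=\binom{s+e}{s}$ and $t=\nu^2$. A point $b\in\A^t$ lists the coefficients of $\nu$ polynomials of degree at most $e$ in $s$ variables. Let $Y_b\subset\A^s$ be their common zero set. Let $T$ be the set of $b\in\Z^t$ for which $Y_b$ is irreducible, $d$-dimensional and non-negative.

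\begin{lemma}\label{lem:family}
Let $B\subset\A^t$ be a subvariety in which $T\cap B$ is Zariski dense, and let $\eps>0$. There are a proper closed subset $B_1\subset B$ and a constant $C$ with the following property. If $b\in T\cap(B\setminus B_1)$ and $N\geq\max\{2,|b|\}$, then $Y_b(N)$ is covered by at most $CN^\eps$ hypersurfaces of degree at most $C$, none of which contains $Y_b$.
\end{lemma}

\begin{proof}
All constants in this proof are independent of $b$ and $N$. The variety $B$ is defined over $\Q$, because its rational points are dense.

\smallskip
\emph{Step 1: the general member.} The condition that $Y_b$ be irreducible of dimension $d$ is constructible. It holds on a dense subset of $B$, and hence on a dense open subset. Therefore the set
\[
\{(b,x):b\in B,\ x\in Y_b\}
\]
has exactly one irreducible component $V$ which dominates $B$, and $V$ is defined over $\Q$. By generic smoothness there is a polynomial $g\in\Z[b,x]$ which vanishes on all other components, such that $V^\circ=V\cap\{g\neq0\}$ is non-empty, lies over the smooth locus of $B$, and is smooth over $B$.

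We claim that $Y_\beta$ is non-negative whenever $\beta\in B$ lies on no proper closed subset defined over $\Q$. Suppose not. Take a model $(X,D)$ of $Y_\beta$, together with the data which Lemma \ref{lem:bdpp} provides for $M=K_X+D$. All of these are defined over a finitely generated $\Q$-algebra $\mathcal R\subset\C$ containing $\Q[\beta]\cong\Q[B]$. After inverting a non-zero element of $\mathcal R$, they spread out over $\operatorname{Spec}\mathcal R$, in such a way that each complex fibre consists of a model of the corresponding $Y_b$ and of data as in Lemma \ref{lem:bdpp}, with the same intersection number. The image of $\operatorname{Spec}\mathcal R$ contains a dense open subset of $B$, on which $Y_b$ is then negative. This contradicts the density of $T\cap B$.

\smallskip
\emph{Step 2: the fibre power.} Let $\bar B$ be a resolution over $\Q$ of the closure of $B$ in $\Pp^t$, which is an isomorphism over the smooth locus. Choose a very ample divisor $L$ on $\bar B$, defined over $\Q$, such that $K_{\bar B}+L$ is linearly equivalent to an effective divisor. If $B$ is a point, take $L=0$. By (H2) there is a $C_1$ such that
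\begin{equation}\label{eq:hL}
h_L(b)\leq C_1\log N+O(1)
\end{equation}
for all $b\in B(N)$ outside a proper closed subset. Only now do we choose $r$. We put $\delta=\eps/s$ and take $r$ so large that
\begin{equation}\label{eq:r}
c:=(r-1)d-1\quad\text{satisfies}\quad c\delta\geq C_1+2 .
\end{equation}

Let $U$ be the $r$-fold fibre product of $V^\circ$ over $B$. Its points are the tuples $(b,x_1,\dots,x_r)$ with $b\in B$, $x_i\in Y_b$ and $g(b,x_i)\neq0$ for all $i$. It is smooth over $B$ with irreducible general fibre, so it is a smooth variety.

By resolving the closure of $U$ in $\bar B\times\Pp^{sr}$ we obtain a smooth projective variety $X$ over $\Q$ which contains $U$ as an open subset. It comes with morphisms $\pi\colon X\to\bar B$ and $\xi\colon X\to\Pp^{sr}$. We may assume that $D=\xi^{-1}(H_\infty)$ is snc, where $H_\infty$ is the hyperplane at infinity. Note that $D$ does not meet $U$.

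For general $b$, the fibre $F$ of $\pi$ over $b$, together with $D|_F$, is a model of $Y_b^r$. In particular $\pi$ has connected fibres. By Step 1 and Lemma \ref{lem:model}, $K_F+D|_F$ is pseudo-effective for very general $b$. For a general $H\in|L|$, both $H$ and $D+\pi^*H$ are snc by Bertini's theorem. Lemma \ref{lem:fujino}, applied to these two divisors, shows that
\begin{equation}\label{eq:psef1}
K_X+D+\pi^*L\quad\text{is pseudo-effective.}
\end{equation}
If $B$ is a point, this follows from Lemma \ref{lem:model} alone. What matters is that $L$ does not depend on $r$.

\smallskip
\emph{Step 3: blowing up the diagonal.} The diagonal $\Lambda=\{x_1=\dots=x_r\}\subset U$ is isomorphic to $V^\circ$. It is smooth of codimension $c+1$, and its ideal is generated by the coordinates of the differences $x_i-x_1$. We blow up its closure in $X$ and resolve singularities outside the preimage of $U$. This gives a birational morphism $\mu\colon X'\to X$ from a smooth projective variety over $\Q$, which over $U$ is the blow-up of $\Lambda$, and for which $D'=\mu^{-1}(D)$ is snc.

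Let $E\subset X'$ be the closure of the exceptional divisor over $\Lambda$. Since $U$ does not meet $D$, the effective divisor $R$ in \eqref{eq:ram} contains $E$ with multiplicity $c$. Together with \eqref{eq:psef1} this shows that
\begin{equation}\label{eq:psef2}
K_{X'}+D'+\mu^*\pi^*L-cE\quad\text{is pseudo-effective.}
\end{equation}

\smallskip
\emph{Step 4: an upper bound for $h_E$.} Let $P=(b,x_1,\dots,x_r)\in U\setminus\Lambda$ have integer coordinates of absolute value at most $N$. We regard $P$ as a point of $X'(\Q)$. The estimates in this step hold for all such $P$ outside a proper closed subset of $X'$ which is independent of $N$.

Fix an ample divisor $A$ on $X'$. The morphism $X'\to\Pp^t\times\Pp^{sr}$ is birational onto its image, so (H2) gives
\[
h_A(P)\leq C_2\log N+O(1)
\]
for some $C_2\in\N$. Put $\eta=1/(2C_2)$.

The $x_i$ are integral, so the local heights of $\xi(\mu(P))$ with respect to $H_\infty$ vanish at all primes. As $D'\leq\mu^*\xi^*H_\infty$, it follows that $\sum_p\lambda_{D',p}(P)\leq O(1)$. Lemma \ref{lem:vojta} now gives
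\[
h_{K_{X'}+D'}(P)\leq\eta h_A(P)+O(1).
\]
On the other hand, \eqref{eq:psef2} and (H1) give
\[
h_{K_{X'}+D'}(P)+h_L(b)-c\,h_E(P)\geq-\eta h_A(P)-O(1).
\]
Combining these inequalities with \eqref{eq:hL}, we arrive at
\begin{equation}\label{eq:upper}
c\,h_E(P)\leq(C_1+1)\log N+O(1).
\end{equation}

\smallskip
\emph{Step 5: a lower bound for $h_E$.} Suppose in addition that for some prime $p>N^\delta$
\begin{equation}\label{eq:cong}
x_1\equiv\dots\equiv x_r\pmod p\qquad\text{and}\qquad p\nmid g(b,x_1).
\end{equation}
We spread out $X'$, $E$ and the blow-up $\mu^{-1}(U)\to U$ over a ring $\Z[1/q]$, and take $N$ so large that $p\nmid q$. The coordinates of $P$ are integers and all $g(b,x_i)$ are prime to $p$, so $P$ is a $\Z_p$-point of $U$. By properness it lifts to a $\Z_p$-point of the blow-up. There the ideal of $E$ is generated by the coordinates of the $x_i-x_1$, and at $P$ these are all divisible by $p$. Hence $\lambda_{E,p}(P)\geq\log p$. The other local heights have sum at least $-O(1)$, so \eqref{eq:r} gives
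\[
c\,h_E(P)\geq c\log p-O(1)\geq(C_1+2)\log N-O(1).
\]
This is incompatible with \eqref{eq:upper} once $N$ exceeds a constant $N_0$. Thus $P$ must lie in the closed set excluded in Step 4.

We conclude that there is a fixed polynomial $G(b,x_1,\dots,x_r)$, not identically zero on $U$, with the following property. If $N\geq N_0$, then $G$ vanishes at every integral point of $U$ of norm at most $N$ which satisfies \eqref{eq:cong} for some prime $p>N^\delta$. Here we have included the points of $\Lambda$ by choosing $G$ to vanish on $\Lambda$.

\smallskip
\emph{Step 6: the hypersurfaces.} The image of $U\cap\{G\neq0\}$ in $B$ contains a dense open subset, whose complement we take as $B_1$. Let $b\in T\cap(B\setminus B_1)$ and $N\geq\max\{2,|b|\}$. Then $g(b,\cdot)$ is not identically zero on $Y_b$, and $G(b,\cdot)$ is not identically zero on $Y_b^r$. If $N<N_0$, there are $O(1)$ points, each on a hyperplane which does not contain $Y_b$. So we assume $N\geq N_0$.

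The points with $g(b,x)=0$ lie on one hypersurface of the required kind. For the other $x\in Y_b(N)$ we have $1\leq|g(b,x)|\leq N^{C_3}$ with a constant $C_3$. So $g(b,x)$ has at most $C_3/\delta$ prime factors greater than $N^\delta$. After enlarging $N_0$, we can fix $\lfloor C_3/\delta\rfloor+1$ primes in $(N^\delta,2N^\delta]$. Each of the remaining points then belongs to a set
\[
\Sigma=\{x\in Y_b(N):x\equiv y\pmod p\},
\]
where $p$ is one of these primes, $y\in(\Z/p\Z)^s$ and $g(b,y)\not\equiv0\pmod p$. There are $O(N^{s\delta})=O(N^\eps)$ such sets.

By Step 5, $G(b,\cdot)$ vanishes on $\Sigma^r$. Let $j$ be minimal such that it vanishes on $\Sigma^j\times Y_b^{r-j}$. Then $j\geq1$, and there is a point of $\Sigma^{j-1}\times Y_b^{r-j+1}$ at which it does not vanish. We keep all entries of this point fixed except the $j$-th one. The result is a polynomial in $s$ variables, of degree at most $\deg G$, which vanishes on $\Sigma$ but not on $Y_b$.
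\end{proof}

Next we remove the exceptional set $B_1$ and the condition on the size of the coefficients.

\begin{lemma}\label{lem:uniform}
For $s,e\in\N$ and $\eps>0$ there is a constant $C$ with the following property. If $Y\subset\A^s$ is a non-negative subvariety of positive dimension and of degree at most $e$, and if $N\geq2$, then $Y(N)$ is covered by at most $CN^\eps$ hypersurfaces of degree at most $C$, none of which contains $Y$.
\end{lemma}

\begin{proof}
We may fix $d=\dim Y$. Apply Lemma \ref{lem:family} to each irreducible component of the Zariski closure of $T$. The parameters $b\in T$ which are left over have a closure of smaller dimension, and we repeat the argument with its components. After at most $t+1$ rounds we have the conclusion of Lemma \ref{lem:family} for all $b\in T$, with a constant depending only on $s$, $e$ and $\eps$.

Now let $Y$ be as in the statement. If some polynomial of degree at most $e$ vanishes on $Y(N)$ but not on $Y$, there is nothing more to prove. Otherwise $Y$ and $Y(N)$ are annihilated by the same space of polynomials of degree at most $e$. The common zero set of this space is $Y$, because a variety of degree at most $e$ is cut out by polynomials of degree at most $e$ (see \cite[Proposition 3]{He}).

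This space is the kernel of an integer matrix with $\nu$ columns and entries of absolute value at most $N^e$. By Cramer's rule it is spanned by $\nu$ integer vectors of norm at most $N'=\nu!\,N^{e\nu}$. Thus $Y=Y_b$ for some $b\in T$ with $|b|\leq N'$. It remains to apply the first paragraph with $N'$ and $\eps/(e\nu)$ in place of $N$ and $\eps$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:points}]
We use induction on $\dim V$, for all $e$ and $\eps$ simultaneously. The claim is trivial if $V$ is a point, and also if $V$ is negative, since then no point is counted. Otherwise Lemma \ref{lem:uniform} covers $V(N)$ by $CN^{\eps/2}$ hypersurfaces of degree at most $C$ which do not contain $V$. By B\'ezout's inequality, each of them meets $V$ in at most $eC$ irreducible components, all of degree at most $eC$ and of smaller dimension. A point which lies on no negative subvariety of $V$ lies on no negative subvariety of such a component. By induction each component contributes $O_{s,e,\eps}(N^{\eps/2})$ points.
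\end{proof}

\section{Upper bounds on sums of $k$ unit fractions}\label{sec:fixed}

We now combine Sections \ref{sec:sub} and \ref{sec:points} to prove Theorems \ref{thm:main} and \ref{thm:signed}.

\begin{proof}[Proof of Theorem \ref{thm:signed}]
We may assume $N\geq2$. Let $(a_1,\dots,a_k)$ be one of the tuples to be counted, and let $w$ be the integer $\sum_{i=1}^k\frac{c_i}{a_i}$. Clearly $|w|\leq kN$.

To bound the $a_i$, suppose that the terms are numbered so that $|c_1/a_1|\geq\dots\geq|c_k/a_k|$. For each $j$ the number
\[
\sum_{i\geq j}\frac{c_i}{a_i}=w-\sum_{i<j}\frac{c_i}{a_i}
\]
is non-zero and has a denominator dividing $a_1\cdots a_{j-1}$. Therefore
\[
\frac1{|a_1\cdots a_{j-1}|}\leq k\Big|\frac{c_j}{a_j}\Big|\leq\frac{kN}{|a_j|},
\]
and by induction $|a_j|\leq(kN)^{2^{j-1}}$. So, whatever the numbering, $P=(a_1,\dots,a_k,w)$ is an integral point of norm at most $(kN)^{2^k}$ on the hypersurface
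\begin{equation}\label{eq:hyp}
w\prod_{j=1}^ka_j=\sum_{i=1}^kc_i\prod_{j\neq i}a_j
\end{equation}
of degree $k+1$ in $\A^{k+1}$.

Let $Y$ be any subvariety of \eqref{eq:hyp} which contains $P$, and let $(X,D)$ be a model of $Y$. The coordinates pull back to regular functions on $X\setminus D$. Neither the $a_i$ nor the subsums $\sum_{i\in I}\frac{c_i}{a_i}$ vanish at $P$, so they are non-zero rational functions on $Y$. On $Y$ we have $w=\sum\frac{c_i}{a_i}$, so the $a_i$ generate the function field of $Y$. Thus the functions $a_i/c_i$ satisfy the hypotheses of Lemma \ref{lem:geom}, and $Y$ is non-negative.

Hence $P$ lies on no negative subvariety of \eqref{eq:hyp}. We apply Theorem \ref{thm:points} to each of the at most $k+1$ irreducible components of \eqref{eq:hyp}, with $(kN)^{2^k}$ and $2^{-k}\eps$ in place of $N$ and $\eps$. This gives $O_{k,\eps}(N^\eps)$ possibilities for $P$.
\end{proof}

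\begin{proof}[Proof of Theorem \ref{thm:main}]
Take $c_1=\dots=c_k=N=n$ in Theorem \ref{thm:signed}. A solution of \eqref{eq:main} satisfies $\sum\frac n{a_i}=m\in\Z$, and all its subsums are positive. Since the $a_i$ determine $m$, the bound applies to all numerators together.
\end{proof}

\section{Upper bounds on sums of many unit fractions}\label{sec:many}

It remains to prove Theorem \ref{thm:many} and Corollary \ref{cor:one}. As in the lifting method of Browning and Elsholtz \cite{BE}, we estimate the first denominators trivially and apply a bound for short sums to the rest. The gain is that the short sums may now have any fixed length without any increase in the exponent.

Bounds of the following type are classical. We include a proof, since it is important here that no factor $j^{2^j}$ appears.

\begin{lemma}\label{lem:gap}
Let $j\geq0$ and $m,n,a_1,\dots,a_j\in\N$. If $\rho=\frac mn-\sum_{i=1}^j\frac1{a_i}$ is positive, then $\rho\geq(12n)^{-2^j}$.
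\end{lemma}

\begin{proof}
Put $R_0=n$ and $R_j=n(2j)^jR_0\cdots R_{j-1}$ for $j\geq1$. We show by induction that $\rho\geq1/R_j$, which is clear for $j=0$. Let $a_1\leq\dots\leq a_j$. If $a_{i+1}\geq2jR_i$ for some $0\leq i<j$, then the induction hypothesis for the first $i$ terms gives
\[
\rho\geq\frac1{R_i}-\frac j{a_{i+1}}\geq\frac1{2R_i}\geq\frac1{R_j}.
\]
Otherwise $\rho\geq1/(na_1\cdots a_j)\geq1/R_j$.

We have $R_{j+1}\leq6(j+1)R_j^2$ for all $j\geq0$. The numbers $S_j=6(j+2)R_j$ therefore satisfy $S_{j+1}\leq S_j^2$ and $S_0=12n$. Hence $R_j\leq(12n)^{2^j}$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:many}]
Fix $l\in\N$ with $2^{3-l}\leq\eps/2$. Let $k>l$ and $j=k-l$. In a solution of \eqref{eq:main} with $a_1\leq\dots\leq a_k$, Lemma \ref{lem:gap} shows that
\[
\frac k{a_{i+1}}\geq\frac mn-\frac1{a_1}-\dots-\frac1{a_i}\geq(12n)^{-2^i}\qquad(0\leq i<k),
\]
whatever the value of $m$. Put $Q=k^j(12n)^{2^j}$. Then there are at most $Q$ choices for $(a_1,\dots,a_j)$, and for each of them $n'=na_1\cdots a_j$ is at most $Q$.

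The last $l$ unit fractions add up to a fraction with denominator $n'$. By Theorem \ref{thm:main} with exponent $1$, there are at most $C_lQ$ choices for them, where $C_l$ depends only on $l$. Using $12n\leq(2n)^4$ we obtain
\[
\sum_{m\geq1}f_k(m,n)\leq C_lQ^2\leq C_lk^{2k}(2n)^{2^{k-l+3}}\leq C_lk^{2k}(2n)^{\eps2^{k-1}}.
\]
For large $k$ we have $C_lk^{2k}\leq2^{\eps2^{k-1}}$, and the theorem follows.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:one}]
Part (1) is the case $n=1$ of Theorem \ref{thm:many}. The equation in part (2) has at most $(k+1)!\,f_{k+1}(1,1)$ solutions. Part (3) follows from $v(k)\leq kf_k(1,1)+2$.

For part (4), fix $C\in\N$ and let $n$ be large in terms of $C$. Put $j=\lfloor\log_2\log n\rfloor-5$, so that $12^{2^j}\leq n^{1/12}$. We count the integers $1\leq u\leq\sqrt n$ for which there is a representation
\[
1-\frac un=\sum_{i=1}^k\frac1{a_i},\qquad a_1\leq\dots\leq a_k,\qquad k\leq j+C .
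\]
For $0\leq i\leq\min\{j,k\}$, Lemma \ref{lem:gap} applied to the fraction $\frac11$ gives
\[
\Big(1-\frac un\Big)-\frac1{a_1}-\dots-\frac1{a_i}\geq12^{-2^i}-\frac un\geq\frac12\cdot12^{-2^i}.
\]
The left hand side vanishes for $i=k$, so $k>j$. It also follows that $a_{i+1}\leq2(j+C)12^{2^i}$ for $0\leq i<j$. Both the number of choices for $(a_1,\dots,a_j)$ and the product $a_1\cdots a_j$ are therefore at most
\[
(2j+2C)^j\,12^{2^j}\leq n^{1/10}.
\]
For each choice, the remainder is a sum of at most $C$ unit fractions and has the denominator $na_1\cdots a_j\leq n^2$. By Corollary \ref{cor:A} it can take only $O_C(n^{1/10})$ values, and each value determines $u$. So only $O_C(n^{1/5})$ of the $\lfloor\sqrt n\rfloor$ integers $u$ are counted. Hence $\ell(n)>j+C$ for all large $n$. As $C$ was arbitrary, part (4) follows.
\end{proof}

\end{document}
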